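\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\newcommand{\Cf}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Schr\"odinger equation with short-range potentials]
{Positive solutions for the nonlinear Schr\"odinger equation with short-range potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the solvability of the nonlinear Schr\"odinger equation
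\[
-\Delta u+V(y)u=u^p,\quad u>0\ \text{ in }\R^N,\quad u\in H^1(\R^N),
\]
where $N\ge3$, $1<p<\frac{N+2}{N-2}$ and $V$ is a positive potential tending to $1$ at infinity, with no symmetry or smallness. The classical theorems of Bahri--Li and Bahri--Lions require an exponential rate. We prove that the Coulomb bound $V\le1+C/|y|$ is enough in every dimension, provided some derivative of $V$ is $O(|y|^{1-N-\sigma})$. Without any regularity, we obtain a solution when $(V-1)_+\in L^{N/(N-1)}$, and for almost every $\mu>0$ when $V=1+\mu q$ with $0\le q\le C/|y|$. In the last case there are infinitely many solutions unless the local averages of $q$ decay exponentially. The proofs use min-max classes made of many bumps on circles and on arcs.
\end{abstract}

\maketitle

\section{Introduction}

We are interested in the problem
\begin{equation}\label{eq}
\begin{cases}
-\Delta u+V(y)u=u^p,\quad u>0&\text{in }\R^N,\\
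u\in H^1(\R^N),
\end{cases}
\end{equation}
whose solutions are the profiles of standing waves of the focusing Schr\"odinger equation. Throughout, $N\ge3$, $1<p<\frac{N+2}{N-2}$, and

\smallskip
$(\mathbf V_0)$: $V\in L^\infty(\R^N)$, $\inf V>0$, and $V(y)\to1$ as $|y|\to\infty$.
\smallskip

For $V\equiv1$ the solutions are the translates $U_x=U(\cdot-x)$ of one radially decreasing function $U$, which is comparable to $(1+|y|)^{-\frac{N-1}2}e^{-|y|}$. The quadratic form of $-\Delta+1-pU^{p-1}$ is coercive on the $H^1$-orthogonal complement of $U,\partial_1U,\dots,\partial_NU$. See \cite{GNN,K,We}.

If $V\le1$, then \eqref{eq} has a ground state \cite{L}. If $V\ge1$ and $V\not\equiv1$ there is none. The argument of Benci and Cerami \cite{BC} still gives a solution when $V-1$ is small, for instance in $L^{N/2}$; see the survey \cite{C}. For large perturbations the basic results are those of Bahri and Li \cite{BLi} and of Bahri and Lions \cite{BL}. They are stated for a coefficient in front of $u^p$, and a version for potentials is in \cite{CM}. In the present setting their hypothesis reads $V\le1+Ce^{-\delta|y|}$, for a suitable $\delta>0$.

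For algebraic decay, the known results rest on symmetry, on smallness, or on a precise expansion of $V$. Wei and Yan \cite{WY} found infinitely many solutions, with bumps on a large circle, when $V$ is radial and $V-1\sim a|y|^{-m}$, $a>0$, $m>1$. Duan and Musso \cite{DM} placed the bumps on two parallel circles. Gao and Guo \cite{GG} proved that these double-tower solutions are non-degenerate in a symmetric class, and glued further towers to them. Radial symmetry was removed in the plane by del Pino, Wei and Yao \cite{DWY}, for potentials with a radial leading term; see \cite{HLWW} for higher dimensions. Molle and Passaseo \cite{MP} treat potentials which are exponentially close to radial ones, and small potentials are treated in \cite{CPS,AW}.

A more basic question is still open, and is singled out in the introduction of \cite{DWY}: \emph{does \eqref{eq} have a solution for every $V$ satisfying $(\mathbf V_0)$?} We address it for short-range and Coulomb potentials. We use the following assumptions.

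\smallskip
$(\mathbf V_1)$: $V(y)\le1+\dfrac{C}{|y|}$ for some constant $C$.

$(\mathbf V_2)$: for some integer $j\ge1$ and some $\sigma>0$, $V$ is of class $C^j$ outside a ball and $|D^jV(y)|=O(|y|^{1-N-\sigma})$ as $|y|\to\infty$.
\smallskip

Our main results are the following.

\begin{theorem}\label{th1}
If $V$ satisfies $(\mathbf V_0)$, $(\mathbf V_1)$ and $(\mathbf V_2)$, then \eqref{eq} has a solution.
\end{theorem}

The next two theorems need no regularity. The first of them is also a step in the proofs of the other two.

\begin{theorem}\label{th2}
If $V$ satisfies $(\mathbf V_0)$ and $(V-1)_+\in L^{N/(N-1)}(\R^N)$, then \eqref{eq} has a solution.
\end{theorem}

\begin{theorem}\label{th3}
Let $q\in L^\infty(\R^N)$ satisfy $0\le q(y)\le C/|y|$, and let $V=1+\mu q$. Then \eqref{eq} has a solution for almost every $\mu>0$. If in addition
\begin{equation}\label{slow}
\limsup_{|a|\to\infty}\frac1{|a|}\log\int_{B_1(a)}q=0,
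\end{equation}
then \eqref{eq} has infinitely many solutions, with distinct energies, for almost every $\mu>0$.
\end{theorem}

\begin{remark}
Since $j$ is arbitrary, Theorem \ref{th1} covers every potential satisfying $(\mathbf V_0)$ and $D^j(V-1)=O(|y|^{-1-\eps j})$ for all $j\ge0$ and some $\eps>0$. No sign, lower bound or limit profile is imposed on $V-1$, and $V$ is arbitrary on compact sets. For $N=3$, Theorem \ref{th2} removes the smallness condition in $L^{N/2}$. Condition \eqref{slow} asks for slow decay along a single sequence of points.
\end{remark}

\begin{remark}
The method of Bahri and Coron \cite{BCo}, used in \cite{BL}, works with the top homology class of the space of $k$ bumps on a sphere of radius $R$. As in \cite{WY}, we let $k$ grow with $R$. To fill the sphere one needs about $R^{N-1}$ bumps, and their potential energy is too large under $(\mathbf V_1)$. A circle is filled by about $R$ bumps in every dimension. We therefore use a lower class, formed by bumps on a family of parallel circles. We detect it, when $k$ is a power of $2$, by a theorem of Fuks and Vassiliev on configuration spaces. For Theorem \ref{th3} we take the two bumps of the Bahri--Li linking and join them by a chain of labelled bumps. We then apply the monotonicity trick of Struwe \cite{S}.
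\end{remark}

\begin{remark}
We do not settle the question of \cite{DWY} in full. General potentials decaying more slowly than $1/|y|$ are not covered, and we do not know whether the exceptional null set in Theorem \ref{th3} is empty.
\end{remark}

The plan is as follows. Section \ref{s2} contains an energy estimate for sums of many bumps, and describes the sublevel sets when there is no solution. Theorems \ref{th2}, \ref{th1} and \ref{th3} are proved in Sections \ref{s3}, \ref{s4} and \ref{s5}. A reduction which is uniform in the number of bumps and two basic estimates are left to Appendices \ref{aA} and \ref{aB}.

\section{The variational setting}\label{s2}

Let $\|\cdot\|$ and $|\cdot|_t$ be the norms of $H^1(\R^N)$ and $L^t(\R^N)$. Put
\[
\|u\|_V^2=\int|\nabla u|^2+Vu^2,\qquad I(u)=\frac12\|u\|_V^2-\frac1{p+1}\int u_+^{p+1},
\]
\[
r=\frac{p+1}{p-1},\qquad\kappa=\int U^{p+1},\qquad c_0=\Big(\frac12-\frac1{p+1}\Big)\kappa .
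\]
The nonzero critical points of $I$ are the solutions of \eqref{eq}. For $x=(x_1,\dots,x_k)$ we write $W_x=\sum_iU_{x_i}$. We call $\min_{i\ne j}|x_i-x_j|$ the \emph{separation} of $x$. The next lemma is classical \cite{L,BC,BL}.

\begin{lemma}\label{split}
Let $I(u_n)\to c$ and $I'(u_n)\to0$. Along a subsequence, there are a critical point $u_0$ of $I$, an integer $k\ge0$ and $x^n\in(\R^N)^k$ such that $|x_i^n|\to\infty$, the separation of $x^n$ tends to infinity, $\|u_n-u_0-W_{x^n}\|\to0$ and $c=I(u_0)+kc_0$.
\end{lemma}

For $u_+\ne0$ set
\[
E(u)=\frac1\kappa\bigg(\frac{\|u\|_V^2}{|u_+|_{p+1}^2}\bigg)^r .
\]
On the Nehari manifold $\mathcal N=\{u\ne0:\|u\|_V^2=\int u_+^{p+1}\}$ we have $E=I/c_0$, and Palais--Smale sequences of $E|_{\mathcal N}$ are Palais--Smale sequences of $I$. Let
\[
X^a=\{u\in\mathcal N:E(u)<a\}.
\]

For $Y\subset\R^N$, let $\B_k(Y)$ be the space of probability measures on $Y$ with at most $k$ atoms and no other mass, with $\B_0=\emptyset$. Let $\B_k^\circ=\B_k\setminus\B_{k-1}$, and let $\Cf_k(Y)$ be the space of $k$-point subsets of $Y$. For $\nu=\sum a_i\delta_{x_i}$, let $f(\nu)$ be the positive multiple of $\sum a_iU_{x_i}$ which lies in $\mathcal N$.

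A \emph{cube} will mean a closed unit cube with vertices in $\mathbb Z^N$. The \emph{weight} of a cube $Q$ is
\[
w_Q=\int(V(y)-1)_+\,e^{-\dist(y,Q)}\,dy .
\]
The weights are bounded and tend to $0$ at infinity, and touching cubes have comparable weights.

\begin{lemma}\label{energy}
There is a constant $C$, independent of $k$, such that for $\nu=\sum_{i=1}^ka_i\delta_{x_i}$,
\begin{equation}\label{en1}
E(f(\nu))\le\Theta(\nu)+C\sum_{Q\cap\supp\nu\ne\emptyset}w_Q,\qquad\text{where }\ \Theta(\nu)=\frac1\kappa\int\max_iU_{x_i}^{p+1}.
\end{equation}
Moreover, with $\tau(t)=\frac2\kappa\int_{\{y_1>t/2\}}U^{p+1}$, for any numbering of the atoms,
\begin{equation}\label{en2}
\Theta(\nu)\le k-\sum_{i=2}^k\tau(|x_i-x_{i-1}|).
\end{equation}
\end{lemma}

\begin{proof}
Let $u=\sum a_iU_{x_i}$ and $h=\max_iU_{x_i}$. By the equation for $U$,
\[
\|u\|^2=\int u\sum_ia_iU_{x_i}^p\le\int h^{p-1}u^2 .
\]
Assign each atom to one cube containing it, and let $a_Q$ be the mass assigned to $Q$. The sums below run over the cubes with $a_Q>0$. We have $u\le C\sum a_Qe^{-\dist(\cdot,Q)}$, so $u^2\le C\sum a_Q^2e^{-\dist(\cdot,Q)}$ by the Cauchy--Schwarz inequality. Also $u\ge ca_Q$ on $Q$. Hence
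\[
\int(V-1)_+u^2\le C\sum w_Qa_Q^2\le\int bu^2,\qquad b=C'\sum w_Q\mathbf 1_Q .
\]
H\"older's inequality gives $\|u\|_V^2\le|h^{p-1}+b|_r\,|u|_{p+1}^2$. Since $h$ and $b$ are bounded, $(h^{p-1}+b)^r\le h^{p+1}+Cb$, and \eqref{en1} follows. To get \eqref{en2}, integrate
\[
h^{p+1}\le\sum_{i=1}^kU_{x_i}^{p+1}-\sum_{i=2}^k\min(U_{x_i},U_{x_{i-1}})^{p+1}.\qedhere
\]
\end{proof}

In the rest of this section, and in Sections \ref{s3} and \ref{s4}, we argue by contradiction and assume
\begin{equation}\label{H}
\text{problem \eqref{eq} has no solution.}\tag{H}
\end{equation}
By Lemma \ref{split}, $E|_{\mathcal N}$ then has Palais--Smale sequences only at the levels $1,2,\dots$. So $E\ge1$ by Ekeland's principle, that is,
\begin{equation}\label{sob}
\|v\|_V^2\ge\kappa^{1/r}|v_+|_{p+1}^2\qquad\text{for all }v\in H^1(\R^N).
\end{equation}
The same inequality holds with $\|v\|$ on the left. By the deformation lemma, the inclusion $X^a\subset X^{k+1}$ induces an isomorphism in homology for $k<a\le k+1$.

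All homology and cohomology groups have coefficients in $\mathbb Z_2$. We write $S_\rho=\partial B_\rho(0)$. If $Y$ is a sphere or a finite polyhedron, the pair $(\B_k(Y),\B_{k-1}(Y))$ is compact and triangulable. Its homology, which we denote by $\mathcal H_k(Y)$, is thus the homology of locally finite chains in $\B_k^\circ(Y)$. In particular, a properly embedded submanifold of the manifold $\B_k^\circ(S_\rho)$ defines a class in $\mathcal H_k(S_\rho)$. For fixed $k$ and large $\rho$, Lemma \ref{energy} gives $f(\B_j(S_\rho))\subset X^{j+1}$ for all $j\le k$. So there is a map
\[
f_*:\mathcal H_k(S_\rho)\to H_*(X^{k+1},X^k).
\]
We now localize this map near sums of $k$ distant bumps. For $x\in(\R^N)^k$ let
\[
d(u,x)=\|u-W_x\|+\max_i|x_i|^{-1}+\max_{i\ne j}|x_i-x_j|^{-1},
\]
and put $d(u)=\inf_xd(u,x)$ and $\cV_\gamma=\{u\in\mathcal N:d(u)<\gamma\}$. Let $\gamma$ be small. If $d(u,x)<\gamma$ and $d(u,x')<\gamma$, then $|x_i-x_i'|\le1$ for all $i$ after renumbering. Averaging corresponding points with a partition of unity, we get a continuous map
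\[
\xi:\cV_\gamma\to\Cf_k(\R^N\setminus\{0\})
\]
such that, up to numbering, $|\xi_i(u)-x_i|\le1$ whenever $d(u,x)<\gamma$.

\begin{proposition}\label{local}
Assume \eqref{H}. Let $k\ge1$ and let $\gamma>0$ be small. There is $\delta>0$ such that, for each $\delta'\in(0,\delta]$, there is an open set $\cO\subset\cV_\gamma\cap X^{k+\delta'}$ with the following properties for all large $\rho$. Put $\cO^-=\cO\cap X^{k-\delta}$ and
\[
G=\{\nu\in\B_k(S_\rho):E(f(\nu))>k-2\delta\},\qquad K=\{\nu\in G:E(f(\nu))\ge k-\delta\}.
\]
\begin{enumerate}
\item[(a)] $G\subset\B_k^\circ(S_\rho)$ and $f(G)\subset\cO$. For $\nu\in G$, the points of $\xi(f(\nu))$ are within distance $1$ of the corresponding atoms of $\nu$.
\item[(b)] Let $\alpha\in\mathcal H_k(S_\rho)$, and let $\alpha_G$ be its image in $H_*(\B_k,\B_k\setminus K)\cong H_*(G,G\setminus K)$. Then $f_*\alpha=0$ if and only if $f_*\alpha_G=0$ in $H_*(\cO,\cO^-)$.
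\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $\rho_n\to\infty$, $\nu_n\in\B_k(S_{\rho_n})$ and $\liminf E(f(\nu_n))\ge k$. By Lemma \ref{energy}, $\nu_n$ has $k$ atoms and their separation tends to infinity. If $a_i$ are their masses, it follows that
\begin{equation}\label{ampl}
E(f(\nu_n))=\Big(\sum a_i^2\Big)^r\Big(\sum a_i^{p+1}\Big)^{-\frac2{p-1}}+o(1).
\end{equation}
By H\"older's inequality the main term is at most $k$, with equality only for equal masses. So $a_i\to1/k$. Consequently, if $\delta$ is small and $\rho$ is large, each $\nu\in G$ has $k$ atoms $x_i$, and $d(f(\nu),x)<\gamma/2$.

By Lemma \ref{split} there is $\beta>0$ such that $\|\nabla E|_{\mathcal N}\|\ge\beta$ where $|E-k|\le\frac12$ and $d\ge\gamma/4$. Cutting off the normalized gradient, we get a flow on $\mathcal N$ of speed at most $1$ along which $E$ does not increase. It decreases $E$ at rate at least $\beta$ where $|E-k|\le\frac14$ and $d\ge\gamma/3$. We also require $\delta<\min(\frac14,\frac{\beta\gamma}4)$, and set
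\[
g=\min\{1,(2-2d/\gamma)_+\},\qquad\widetilde X=\{E<k-\delta+(\delta+\delta')g\},\qquad\cO=\widetilde X\cap\cV_\gamma .
\]
Then $X^{k-\delta}\subset\widetilde X\subset X^{k+\delta'}$. The function $g$ is $\frac2\gamma$-Lipschitz and equals $1$ where $d\le\gamma/2$. Hence $E-(\delta+\delta')g$ does not increase along the flow while $|E-k|\le\delta$, and $\widetilde X$ is positively invariant. On $X^{k+\delta'}\setminus\widetilde X$ we have $d>\gamma/2$, so the flow carries $X^{k+\delta'}$ into $\widetilde X$ in a fixed time. Thus $\widetilde X\subset X^{k+\delta'}$ is a homotopy equivalence.

Since $\widetilde X$ is the union of the open sets $\cO$ and $X^{k-\delta}$, excision shows that the inclusion $(\cO,\cO^-)\subset(X^{k+1},X^k)$ induces an isomorphism. For large $\rho$, Lemma \ref{energy} gives $f(G)\subset\cV_{\gamma/2}\cap X^{k+\delta'}\subset\cO$. This proves (a). As $f(\B_k\setminus K)\subset X^{k-\delta}$, (b) follows by naturality.
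\end{proof}

\section{Existence of solutions for integrable potentials}\label{s3}

Let $Y$ be a finite polyhedron of dimension $N-1$ whose top cells form a cycle mod $2$. Locally, $\B_k^\circ(Y)$ is a product of $k$ copies of $Y$ and an open simplex. So its top cells form a locally finite cycle, and define a class
\[
\omega_k(Y)\in\mathcal H_k(Y)
\]
of degree $kN-1$. For any polyhedron of dimension $N-1$, a class of this top degree is determined by its multiplicities at generic measures.

The next proposition is the argument of Bahri and Coron \cite{BCo}, in the setting of \cite{BL}. We include the proof to show that it uses no decay rate.

\begin{proposition}\label{top}
Assume \eqref{H}. For each $k\ge1$, $f_*\omega_k(S_\rho)\ne0$ for all large $\rho$.
\end{proposition}

\begin{proof}
The configurations with a point on the ray $\R_+e_1$ form a properly immersed submanifold of $\Cf_k(\R^N\setminus\{0\})$. Let $\theta$ be the dual cohomology class, of degree $N-1$. Let $\sigma_k\in\mathcal H_k(S_\rho)$ be the class of the submanifold
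\[
\Sigma=\{\nu\in\B_k^\circ(S_\rho):\rho e_1\in\supp\nu\}.
\]
Apply Proposition \ref{local} with $\delta'=\delta$. By (a), $\xi\circ f$ is homotopic on $G$ to the map $\nu\mapsto\supp\nu$. Hence $f^*\xi^*\theta\cap(\omega_k)_G=(\sigma_k)_G$, and
\[
f_*(\sigma_k)_G=\xi^*\theta\cap f_*(\omega_k)_G .
\]
By (b), $f_*\sigma_k\ne0$ implies $f_*\omega_k\ne0$.

For $k=1$, $f_*\sigma_1$ is the class of a point, which is not zero because $X^1=\emptyset$. Let $k\ge2$. Near a measure of $\B_{k-1}^\circ(S_\rho)$ with no atom at $\rho e_1$, the closure of $\Sigma$ is the single half-space
\[
\{(1-t)\nu'+t\delta_{\rho e_1}:t\ge0,\ \nu'\in\B_{k-1}^\circ(S_\rho)\}.
\]
Therefore $\partial\sigma_k=\omega_{k-1}$ in the exact sequence of the triple $(\B_k,\B_{k-1},\B_{k-2})$. Since $f$ maps this triple to $(X^{k+1},X^k,X^{k-1})$, we get $\partial f_*\sigma_k=f_*\omega_{k-1}$. The result follows by induction.
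\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{th2}]
Assume \eqref{H}. Let $s=N/(N-1)$ and let $\eps>0$ be small. By Young's inequality $\sum_Qw_Q^s<\infty$. Choose an integer $R$ such that the cubes not contained in $[-R,R]^N$ satisfy $\sum w_Q^s\le\eps^s$.

The $n$-th \emph{layer} consists of the cubes contained in $[-n-1,n+1]^N$ but not in $[-n,n]^N$. For an integer $R'\ge R$, the layers with $R'\le n<2R'$ have total weight at most $4R'\eps$, by H\"older's inequality. So infinitely many layers have weight at most $4\eps$. Fix such a layer $n_0\ge R$, put $A_0=[-n_0,n_0]^N$, and fix
\begin{equation}\label{kbig}
k>1+\frac1\kappa\int U(\dist(y,A_0))^{p+1}dy .
\end{equation}
Then take such a layer $n_1$, so large that $f_*\omega_k(\partial[-n_1,n_1]^N)\ne0$. This is possible by Proposition \ref{top} and the radial homotopy onto $S_{n_1}$.

Number the cubes $Q_1,\dots,Q_M$ of $[-n_1,n_1]^N$ which are not contained in $A_0$ as in Lemma \ref{sep}. Let $A_t=A_0\cup Q_1\cup\dots\cup Q_t$. Each face of $\partial A_t$ belongs to a cube of layer $n_0$, to a cube of layer $n_1$, or to some $Q_i$ with $i\le t$ which shares a face with some $Q_j$ with $j>t$. So the cubes which meet $Y_t=\partial A_t\cup Q_{t+1}$ have total weight at most $C\eps$, with $C=C(N)$. If $\eps$ was chosen small enough, Lemma \ref{energy} gives
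\begin{equation}\label{sweep}
E(f(\nu))\le\Theta(\nu)+\tfrac12\qquad\text{whenever }\supp\nu\subset Y_t .
\end{equation}
Thus $f_*:\mathcal H_k(Y_t)\to H_*(X^{k+1},X^k)$ is defined.

Map the disjoint union $\partial A_t\sqcup\partial Q_{t+1}$ into $Y_t$ by inclusion. The faces covered twice cancel mod $2$. Comparing multiplicities, we see that the class $\omega_k$ of the disjoint union is sent to $\omega_k(\partial A_{t+1})$. This map is homotopic in $Y_t$ to one which collapses $\partial Q_{t+1}$ to a vertex, and the latter sends $\omega_k$ to $\omega_k(\partial A_t)$. Hence $f_*\omega_k(\partial A_t)$ does not depend on $t$, and so $f_*\omega_k(\partial A_0)\ne0$. But \eqref{kbig} and \eqref{sweep} give $f(\B_k(\partial A_0))\subset X^k$. This is a contradiction.
\end{proof}

\section{Existence of solutions for short-range potentials}\label{s4}

Condition $(\mathbf V_2)$ is used only in the following lemma.

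\begin{lemma}\label{balls}
Assume \eqref{H} and $(\mathbf V_2)$. There are $z_n\in\R^N$, $R_n\to\infty$ and $\eta_n\in(0,1]$ such that
\begin{equation}\label{fat}
V\ge1+\eta_n\ \text{ on }B_{R_n}(z_n),\qquad\log\eta_n=o(R_n).
\end{equation}
\end{lemma}

\begin{proof}
By Theorem \ref{th2}, $(V-1)_+\notin L^{N/(N-1)}$. So there are points $y_n$ with $|y_n|\to\infty$ and $V(y_n)-1\ge|y_n|^{1-N-\sigma/2}$. Fix $0<\eps<\min(1,\frac\sigma{2j})$ and put
\[
\rho_n=|y_n|^\eps,\qquad M_n=\sup_{B_{\rho_n}(y_n)}|V-1|,\qquad g_n(z)=\frac{V(y_n+\rho_nz)-1}{M_n}.
\]
On $B_1(0)$ we have $\sup|g_n|=1$ and $|D^jg_n|\le C|y_n|^{j\eps-\sigma/2}\to0$. By Taylor's formula, a subsequence of $g_n$ converges uniformly to a nonzero polynomial. Hence there are $c>0$ and balls $B_{R_n}(z_n)$, with $R_n=c\rho_n$, on which either $V-1\ge cM_n$ or $V-1\le-cM_n$. In the second case
\[
\int(V-1)U_{z_n}^2\le-c'M_n+Ce^{-R_n}<0
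\]
for large $n$, which contradicts \eqref{sob}. So the first case holds. Finally, $\log M_n=O(\log|y_n|)=o(R_n)$.
\end{proof}

Write points of $\R^N$ as $y=(y_1,y_2,y'')$ with $y''\in\R^{N-2}$. For $k\ge2$ let
\[
\mathcal R_\rho=\{\nu\in\B_k^\circ(S_\rho):\text{all atoms of }\nu\text{ have the same component }y''\}.
\]
Each such measure is carried by one circle. The set $\mathcal R_\rho$ is a properly embedded submanifold of dimension $2k+N-3$. Let $\alpha_k(\rho)\in\mathcal H_k(S_\rho)$ be its class.

We shall use the following remark twice. Number $k\ge4$ points consecutively on a circle of radius at most $kL$. At most $k/4$ of the gaps exceed $8\pi L$, so
\begin{equation}\label{gaps}
|x_i-x_{i-1}|\le8\pi L\quad\text{for at least $k/2$ indices }i\in\{2,\dots,k\}.
\end{equation}

\begin{lemma}\label{dies}
Assume $(\mathbf V_1)$. If $k$ is large, then $f_*\alpha_k(\rho)=0$ for all large $\rho$.
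\end{lemma}

\begin{proof}
By $(\mathbf V_1)$, a cube which meets $S_\rho$ has weight at most $C/\rho$. By Lemma \ref{energy} there is $L$, independent of $k$, such that $E\circ f\le\Theta+\frac12$ on $\B_k(S_\rho)$ for all $\rho\ge kL$. Dilation is therefore a homotopy of maps into $(X^{k+1},X^k)$, and $f_*\alpha_k(\rho)$ is the same for all $\rho\ge kL$. On $\mathcal R_{kL}$, \eqref{en2} and \eqref{gaps} give
\[
E\circ f\le k-\frac k2\tau(8\pi L)+\frac12<k
\]
if $k$ is large. So $f$ maps $\mathcal R_{kL}\cup\B_{k-1}(S_{kL})$ into $X^k$, and $f_*\alpha_k(kL)=0$.
\end{proof}

To show that this class cannot vanish, we need a lower bound for the energy with an exponentially small error. For $u\in\cV_\gamma$, let $\Omega_i$ be the set of points closer to $\xi_i(u)$ than to the other points of $\xi(u)$. Define
\[
m_i(u)=\frac{\int_{\Omega_i}u_+^{p+1}}{\int u_+^{p+1}},\qquad\Psi(u)=\sum_{i=1}^km_i(u)\,\delta_{\xi_i(u)} .
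\]
The map $\Psi$ is continuous from $\cV_\gamma$ to the manifold $\mathcal M=\B_k^\circ(\R^N)$.

\begin{lemma}\label{lower}
Assume \eqref{H} and fix $k\ge2$. There are $c,C>0$ such that the following holds for $\gamma$ small and $\ell$ large. If $u\in\cV_\gamma$, the separation of $\xi(u)$ is at least $\ell$, and $m_i(u)=1/k$ for all $i$, then
\[
E(u)\ge k-Ce^{-c\ell}.
\]
If moreover $V\ge1+\eta$ on one of the balls $B_\ell(\xi_i(u))$, with $0<\eta\le1$, then
\[
E(u)\ge k+c\eta-Ce^{-c\ell}.
\]
\end{lemma}

\begin{proof}
The number $M=\int u_+^{p+1}$ is close to $k\kappa$. For $t\ge\ell/8$ put
\[
\Omega(t)=\{y:\dist(y,\xi(u))>t\},\qquad e(t)=\int_{\Omega(t)}|\nabla u|^2+Vu^2 .
\]
Then $e(t)\le C\gamma^2+Ce^{-t}$ is small. Let $\ell/8\le t\le\ell/4$. Let $u_i=\chi_iu$, where $\chi_i$ is a standard cut-off which equals $1$ on $B_t(\xi_i)$ and $0$ outside $B_{t+1}(\xi_i)$. For some $C_1\ge1$,
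\[
\sum_i\|u_i\|_V^2\le\|u\|_V^2-e(t)+C_1\big(e(t)-e(t+1)\big).
\]
The sets $\Omega(t)$ satisfy a uniform cone condition, so the Sobolev inequality gives
\[
\int(u_i)_+^{p+1}\ge\frac Mk-Ce(t)^{\frac{p+1}2}.
\]
Apply \eqref{sob} to each $u_i$ and add. Since $e(t)$ is small and $p>1$, we get
\begin{equation}\label{cut}
\|u\|_V^2\ge(k\kappa)^{1/r}M^{\frac2{p+1}}+\tfrac12e(t)-C_1\big(e(t)-e(t+1)\big).
\end{equation}

Consider the values $t=\ell/8,\ \ell/8+1,\dots$ up to $\ell/4$. If $C_1(e(t)-e(t+1))\le\frac12e(t)$ for one of them, then \eqref{cut} gives $E(u)\ge k$. Otherwise $e(t+1)\le(1-\frac1{2C_1})e(t)$ for all of them. Then $e(t)\le Ce^{-c\ell}$ for the last one, and \eqref{cut} gives the first claim.

If $V\ge1+\eta$ on $B_\ell(\xi_i)$, then
\[
\|u_i\|_V^2\ge\|u_i\|^2+\eta|u_i|_2^2\ge\kappa^{1/r}|(u_i)_+|_{p+1}^2+c\eta .
\]
So we may add $c\eta$ to the right side of \eqref{cut}, and the second claim follows in the same way.
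\end{proof}

The topological input is the following theorem of Fuks \cite{F} and Vassiliev \cite{Va}; see also \cite{Ka}. Let $\Lambda\subset\Cf_k(\R^{N-1})$ be the submanifold of configurations which lie on a line parallel to the first axis. \emph{If $k$ is a power of $2$, then $\Lambda$ is not zero in locally finite homology mod $2$.} Indeed, $\Lambda$ is the lowest cell of the Fox--Neuwirth decomposition, and its incidence numbers with the cells of the next dimension are the even numbers $\binom ki$, $0<i<k$. By Poincar\'e duality there is a compact piecewise linear cycle $Y\subset\Cf_k(\R^{N-1})$ with
\begin{equation}\label{FN}
\dim Y=(N-2)(k-1),\qquad Y\cdot\Lambda=1\pmod2 .
\end{equation}

\begin{proposition}\label{lives}
Assume \eqref{H} and \eqref{fat}. If $k\ge2$ is a power of $2$, then $f_*\alpha_k(\rho)\ne0$ for all large $\rho$.
\end{proposition}

\begin{proof}
Fix $\gamma$ as in Lemma \ref{lower}, and then $\delta$ as in Proposition \ref{local}. After a dilation, the configurations of $Y$ have separation at least $1$ and lie in a ball $\{|v|\le A\}$. Let $n$ be large and $\ell=R_n/(A+1)$. We attach a ray to each point of each configuration, and define
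\[
Z=\Big\{\frac1k\sum_{i=1}^k\delta_{z_n+(t_i,\ell v_i)}:\ \{v_1,\dots,v_k\}\in Y,\ t_1,\dots,t_k\ge0\Big\}\subset\mathcal M .
\]
Let $Z_0\subset Z$ be the part where some $t_i=0$. Both sets are closed, and $Z$ is a locally finite chain of codimension $2k+N-3$ with boundary in $Z_0$. Intersection with $Z$ therefore defines a homomorphism
\[
\zeta:H_{2k+N-3}(\mathcal M\setminus Z_0,\mathcal M\setminus Z)\to\mathbb Z_2 .
\]

By \eqref{fat} we may assume that $Ce^{-c\ell}<\delta':=\min(\delta,c\eta_n/2)$, with the constants of Lemma \ref{lower}. That lemma gives $E>k-\delta$ on $\Psi^{-1}(Z)$ and $E>k+\delta'$ on $\Psi^{-1}(Z_0)$. Take $\cO$ from Proposition \ref{local} for this $\delta'$. Then
\[
\Psi:(\cO,\cO^-)\to(\mathcal M\setminus Z_0,\mathcal M\setminus Z)
\]
is a map of pairs.

Let $\rho>|z_n|+R_n+1$ be large. For $\nu=\sum a_i\delta_{x_i}\in G$, join $\nu$ to $\Psi(f(\nu))$ by the path $\nu_t$, $0\le t\le1$, which interpolates linearly the corresponding atoms and masses. The atoms of $\nu_t$ have norm at least $\rho-1$, so $\nu_t\notin Z_0$.

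Suppose that $\nu_t\in Z$. Then $x$ has separation at least $\ell-2$. So, uniformly as $n\to\infty$,
\[
\frac1k=(1-t)a_i+t\,m_i(f(\nu))=(1-t)a_i+\frac{t\,a_i^{p+1}}{\sum_ja_j^{p+1}}+o(1).
\]
Without the error term these equations force all the $a_i$ to be equal. By compactness, $a_i=1/k+o(1)$. As in \eqref{ampl}, $E(f(\nu))=k+o(1)$. Hence $\nu\in K$, provided $n$ was chosen large enough in terms of $\delta$. For the same reason $Z\cap\B_k(S_\rho)\subset K$.

We have shown that $\Psi\circ f$ is homotopic to the inclusion, as a map from $(G,G\setminus K)$ to $(\mathcal M\setminus Z_0,\mathcal M\setminus Z)$. Consequently
\[
\zeta\big(\Psi_*f_*\alpha_k(\rho)_G\big)=\mathcal R_\rho\cdot Z .
\]
Each ray in the definition of $Z$ crosses $S_\rho$ once and transversally, in the hemisphere $y_1>0$. In the coordinates $(y_2,y'')$ of this hemisphere, $Z\cap\B_k^\circ(S_\rho)$ is a translate of $\ell Y$ with equal masses, while $\mathcal R_\rho$ is $\Lambda$ with arbitrary masses. By \eqref{FN}, $\mathcal R_\rho\cdot Z=1$. So $f_*\alpha_k(\rho)_G\ne0$, and Proposition \ref{local}(b) completes the proof.
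\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{th1}]
Assume \eqref{H}. Then \eqref{fat} holds by Lemma \ref{balls}. If $k$ is a large power of $2$, Lemma \ref{dies} and Proposition \ref{lives} contradict each other.
\end{proof}

\begin{remark}
The proof shows that $(\mathbf V_2)$ can be replaced by \eqref{fat} in Theorem \ref{th1}.
\end{remark}

\section{Existence of infinitely many solutions}\label{s5}

We no longer assume \eqref{H}. Let $q$ be as in Theorem \ref{th3}, and let $I_\mu$ be the functional $I$ for $V=1+\mu q$. Fix $0<\mu_0<\mu_1$. In this section the constants $c,C$ depend only on $N,p,q,\mu_0,\mu_1$, and not on $k$. For an ordered configuration $x\in(\R^N)^k$ put
\[
P(x)=\int qW_x^2,\qquad T(x)=\sum_{i\ne j}U(x_i-x_j),\qquad\cD=\{x:P(x)+T(x)<\gamma\}.
\]
The following reduction is proved in Appendix \ref{aA}.

\begin{proposition}\label{red}
There is $\gamma>0$, independent of $k$, with the following property. For $x\in\cD$ and $\mu\in[\mu_0,\mu_1]$ there is $u_{x,\mu}\in H^1(\R^N)$ such that $F_\mu(x)=I_\mu(u_{x,\mu})-kc_0$ is of class $C^1$ in $(x,\mu)$, and
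\begin{enumerate}
\item[(i)] $cP-CT\le F_\mu\le CP-cT$;
\item[(ii)] $\partial_\mu F_\mu\ge0$, and $P+T\le C\partial_\mu F_\mu$ wherever $F_\mu\ge0$;
\item[(iii)] $\|I_\mu'(u_{x,\mu})\|\le C|\nabla F_\mu(x)|$.
\end{enumerate}
\end{proposition}

We may assume that $T(x)\le\gamma$ forces separation at least $1$. For such $x$ we have $W_x^2\le CW_x$. Hence
\begin{equation}\label{Psmall}
P(x)\le C_2k/\rho\qquad\text{if }T(x)\le\gamma\text{ and }x_1,\dots,x_k\in S_\rho .
\end{equation}

Assume \eqref{slow} and let $\eps>0$ be small. Put $L=C_2/\eps$, and fix $k\ge4$ with $\frac k2U(8\pi L)>\gamma$. By \eqref{slow} there is a point $a$ with $|a|>kL$ such that $\ell=|a|/(k-1)$ satisfies
\begin{equation}\label{anchor}
k^2U(\ell)<\frac\gamma2,\qquad2\delta:=c\min\Big\{\int qU^2,\int qU_a^2\Big\}-Ck^2U(\ell)>0,
\end{equation}
with $c,C$ as in (i). After a rotation, $a=|a|e_1$. Finally, fix $\bar\rho>|a|$ with $CC_2k/\bar\rho\le\delta$.

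We now define the chains. For $[z]\in\mathbb{RP}^{N-1}$ let $J_z$ be the reflection in $z^\perp$. The vector $J_ze_2$ is tangent to $S_1$ at the point $-J_ze_1$. For $y\in S_1\setminus\{-J_ze_1\}$ there is exactly one circular arc in $S_1$ which starts at $-J_ze_1$ in the direction $J_ze_2$ and ends at $y$. Parametrize it with constant speed by $\lambda:[0,1]\to S_1$. For $\rho>0$ and $0=t_1<t_2<\dots<t_k=1$ put
\[
\Phi(\rho,[z],y,t_2,\dots,t_{k-1})=\big(\rho\lambda(t_1),\dots,\rho\lambda(t_k)\big).
\]
This is a smooth map on a manifold of dimension $2N+k-3$. The subset
\[
\Gamma=\{kL\le\rho\le\bar\rho,\ T\circ\Phi\le\gamma/2\}
\]
is compact, because the separation is at least $1$ on it. By \eqref{gaps} and the choice of $k$, it does not meet $\{\rho=kL\}$. Let $\partial\Gamma$ be the part of $\Gamma$ where $\rho=\bar\rho$ or $T\circ\Phi=\gamma/2$. Then $\Gamma\setminus\partial\Gamma$ is open. By \eqref{Psmall}, $P\circ\Phi\le\eps$ on $\Gamma$, so $\Phi(\Gamma)\subset\cD$. Define
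\[
b(\mu)=\inf_g\max_\Gamma F_\mu\circ g,
\]
where $g$ runs over the continuous maps $\Gamma\to\cD$ which equal $\Phi$ on $\partial\Gamma$. We call these maps admissible.

\begin{lemma}\label{link}
If $\eps$ is small, then for all $\mu\in[\mu_0,\mu_1]$,
\[
\max_{\partial\Gamma}F_\mu\circ\Phi\le\delta<2\delta\le b(\mu)\le C\eps .
\]
\end{lemma}

\begin{proof}
The last inequality follows from (i) with $g=\Phi$. Where $T\circ\Phi=\gamma/2$ we have $F_\mu\circ\Phi\le C\eps-c\gamma/2<0$. Where $\rho=\bar\rho$ we have $F_\mu\circ\Phi\le\delta$. This gives the first inequality.

For the lower bound write $x_i=(s_i,x_i')\in\R\times\R^{N-1}$, and define
\[
\Xi(x)=\Big(x_1',\ x_k',\ \min\{s_1-|a|,-s_k\},\ \big(s_i-(k-i)\ell\big)_{2\le i\le k-1}\Big)\in\R^{2N+k-3}.
\]
If $\Xi(x)=0$, then $x$ has separation at least $\ell$, and either $x_1=a$ or $x_k=0$. If also $x\in\cD$, then $F_\mu(x)\ge2\delta$ by (i) and \eqref{anchor}.

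At a zero of $\Xi\circ\Phi$ we must have $x_1=\rho e_1$, $x_k=-\rho e_1$ and $\rho=|a|$. Since $-J_ze_1=-e_1+2(z\cdot e_1)z$ for $|z|=1$, this means that $[z]=[e_1]$ and $y=-e_1$. The arc is then half of a great circle. It crosses each hyperplane $\{y_1=(k-i)\ell\}$, $2\le i\le k-1$, once and transversally. So $\Xi\circ\Phi$ has exactly one zero, and by \eqref{anchor} it lies in $\Gamma\setminus\partial\Gamma$.

In the variables $[z],y,\rho,(t_i)$, the differential at this zero is block triangular with invertible diagonal blocks. Hence $\Xi\circ\Phi$ has degree $1$ mod $2$ on $\Gamma\setminus\partial\Gamma$. The degree depends only on the boundary values, so $\Xi\circ g$ has a zero for every admissible $g$. Thus $b(\mu)\ge2\delta$.
\end{proof}

It remains to keep the min-max away from $\partial\cD$. This is the only place where we exclude some values of $\mu$.

\begin{lemma}\label{mono}
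Let $\eps$ be small. If $b$ is differentiable at $\mu\in(\mu_0,\mu_1)$ and $b'(\mu)<\sqrt\eps$, then \eqref{eq} has a solution $u$ with $I_\mu(u)\in b(\mu)+c_0\mathbb Z$.
\end{lemma}

\begin{proof}
Write $b=b(\mu)$. For small $h>0$ choose an admissible $g_h$ with $\max F_{\mu+h}\circ g_h\le b+2h\sqrt\eps$. By (ii), $F_\mu\circ g_h$ has the same upper bound. Let $x\in g_h(\Gamma)$ satisfy $F_\mu(x)\ge b-h\sqrt\eps$. Then $F_\mu(x)>0$, and integrating (ii) over $[\mu,\mu+h]$ gives
\begin{equation}\label{inside}
P(x)+T(x)\le3C\sqrt\eps\le\gamma/4 .
\end{equation}

Suppose that $|\nabla F_\mu|\ge\beta$ on $\{x\in\cD:|F_\mu(x)-b|\le\beta\}$, for some $0<\beta<\delta$. Take a descending pseudo-gradient flow on $\cD$, of speed at most $1$, with two properties:
\begin{itemize}
\item it is stationary where $P+T\ge3\gamma/4$ or $|F_\mu-b|\ge\beta$;
\item it decreases $F_\mu$ at rate at least $\beta/2$ where $P+T\le\gamma/2$ and $|F_\mu-b|\le\beta/2$.
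\end{itemize}
By Lemma \ref{link} this flow fixes $\Phi(\partial\Gamma)$. The function $P+T$ is Lipschitz. So a trajectory starting from \eqref{inside} stays in $\{P+T\le\gamma/2\}$ for a time $t_0>0$ independent of $h$. For small $h$, the flow at time $t_0$ turns $g_h$ into an admissible map on which $F_\mu<b$. This is impossible.

Hence there are $x^n\in\cD$ with $F_\mu(x^n)\to b$ and $\nabla F_\mu(x^n)\to0$. By (iii), $u_{x^n,\mu}$ is a Palais--Smale sequence at level $kc_0+b$. Lemma \ref{split} gives a critical point $u$ with $I_\mu(u)\in b+c_0\mathbb Z$. Since $0<b\le C\eps<c_0$, it is not zero.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{th3}]
If \eqref{slow} fails, then $q\in L^1\cap L^\infty$, and Theorem \ref{th2} gives a solution for every $\mu>0$.

If \eqref{slow} holds, carry out the construction with $\eps=4^{-n}$, and call the min-max value $b_n$. It is nondecreasing in $\mu$ by (ii), and $0<b_n\le C4^{-n}$. So the set where $b_n'$ does not exist, or is at least $2^{-n}$, has measure at most $C2^{-n}$. By the Borel--Cantelli lemma, for almost every $\mu\in[\mu_0,\mu_1]$, Lemma \ref{mono} applies for all large $n$. Since $0<b_n(\mu)\to0$, the resulting solutions have infinitely many different energies. As $\mu_0$ and $\mu_1$ are arbitrary, the proof is complete.
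\end{proof}

\appendix

\section{The reduction}\label{aA}

We prove Proposition \ref{red}. Reductions which are uniform in $k$ appear in \cite{LNW,AW}; here we need a version in the energy norm. We write $U_i=U_{x_i}$ and $W=W_x$, we let $\langle\cdot,\cdot\rangle$ be the scalar product of $H^1$, and we allow $\mu\in[0,\mu_1]$. The symbol $o(1)$ refers to $\gamma\to0$, uniformly in $k$, $\mu$ and $x\in\cD$. The separation $\ell$ of $x\in\cD$ tends to infinity as $\gamma\to0$.

\smallskip
\emph{Step 1: the linear problem.} Let $H_x$ be the orthogonal complement of all the $\partial_\alpha U_i$. Let $H^+$ be the subspace of $H_x$ orthogonal to all the $U_i$. Let $H^-$ be the projection of $\operatorname{span}\{U_i\}$ on $H_x$. Then $H_x=H^+\oplus H^-$.

In the Gram matrix of the functions $U_i,\partial_\alpha U_i$, the off-diagonal row sums are $o(1)$. So the projection changes $\sum a_iU_i$ by $o(1)|a|$. Likewise, the matrix $I_0''(W)[U_i,U_j]$ equals $-(p-1)\kappa\,\mathrm{Id}+o(1)$ in operator norm. Also $\int q(\sum a_iU_i)^2\le\gamma|a|^2$. Thus $I_\mu''(W)\le-c$ on $H^-$.

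Choose functions $\chi_0,\dots,\chi_k$ with $\sum\chi_i^2=1$ and $|\nabla\chi_i|\le C/\ell$. For $i\ge1$ we require $\chi_i=1$ on $B_{\ell/6}(x_i)$ and $\chi_i=0$ outside $B_{\ell/3}(x_i)$. Then $W=U_i+o(1)$ on $\supp\chi_i$, and $W=o(1)$ on $\supp\chi_0$. Since $q\ge0$,
\[
I_\mu''(W)[\phi,\phi]\ge\|\chi_0\phi\|^2+\sum_{i=1}^k\Big(\|\chi_i\phi\|^2-p\int U_i^{p-1}(\chi_i\phi)^2\Big)-o(1)\|\phi\|^2 .
\]
For $\phi\in H^+$, exponential decay gives
\[
\sum_i\langle\chi_i\phi,U_i\rangle^2+\sum_{i,\alpha}\langle\chi_i\phi,\partial_\alpha U_i\rangle^2=o(1)\|\phi\|^2 .
\]
The coercivity for one bump now yields $I_\mu''(W)\ge c$ on $H^+$. Testing $I_\mu''(W)(\phi^++\phi^-)$ with $\phi^+-\phi^-$, we see that the restriction of $I_\mu''(W)$ to $H_x$ has a uniformly bounded inverse.

\smallskip
\emph{Step 2: the correction.} Let $\mathcal E=W^p-\sum U_i^p$. By Lemma \ref{inter},
\[
\|I_\mu'(W)\|^2\le C|\mathcal E|_2^2+C\mu^2|qW|_2^2\le o(1)T+C\mu P .
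\]
Since $W$ is uniformly bounded, $\|I_\mu''(W+\phi)-I_\mu''(W)\|\le C\|\phi\|^{\min(1,p-1)}$ for $\|\phi\|\le1$. By the contraction principle there is a unique small $\phi\in H_x$ such that $u=u_{x,\mu}=W+\phi$ satisfies $I_\mu'(u)|_{H_x}=0$. Moreover $\|\phi\|\le C\|I_\mu'(W)\|$, and $\phi$ is of class $C^1$ in $(x,\mu)$ by the implicit function theorem. Hence
\[
I_\mu(u)=I_0(W)+\frac\mu2P+O(\|I_\mu'(W)\|^2).
\]
With Lemma \ref{inter} this gives
\begin{equation}\label{A1}
F_\mu\le CP-cT,\qquad F_0\ge-CT .
\end{equation}

\smallskip
\emph{Step 3: dependence on $\mu$.} Since $\partial_\mu\phi\in H_x$, we have $\partial_\mu F_\mu=\frac12\int qu^2\ge0$. The equation for $\phi$ can be written as $I_0'(W+\phi)\psi=-\mu\int qu\psi$ for all $\psi\in H_x$. So Step 1, with $\mu=0$, gives $\|\phi\|\le C(|\mathcal E|_2+|qu|_2)$. Therefore
\begin{equation}\label{A2}
P\le2\int qu^2+C\|\phi\|^2\le C\partial_\mu F_\mu+o(1)T .
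\end{equation}
Integrating \eqref{A2} from $0$ to $\mu\ge\mu_0$ and using \eqref{A1}, we get (i). If $F_\mu\ge0$, then $T\le CP$ by \eqref{A1}, and \eqref{A2} gives (ii).

\smallskip
\emph{Step 4: dependence on $x$.} The gradient of $I_\mu$ at $u$ has the form $\sum c_{i\alpha}\partial_\alpha U_i$. Differentiating the relations $\langle\phi,\partial_\alpha U_i\rangle=0$, we find
\[
\frac{\partial F_\mu}{\partial x_{j\beta}}=\sum_{i,\alpha}c_{i\alpha}\big(-\langle\partial_\alpha U_i,\partial_\beta U_j\rangle+\delta_{ij}\langle\partial_\alpha\partial_\beta U_i,\phi\rangle\big).
\]
The matrix in brackets is $-\|\partial_1U\|^2\,\mathrm{Id}+o(1)$ in operator norm. This proves (iii).\qed

\section{Basic estimates}\label{aB}

\begin{lemma}\label{inter}
In the notation of Appendix \ref{aA}, $|\mathcal E|_2^2=o(1)T$ and
\[
-CT\le I_0(W)-kc_0\le-cT .
\]
\end{lemma}

\begin{proof}
Let $\Omega_i$ be the set where $x_i$ is the nearest point of $x$, and let $v_i=W-U_i$. On $\Omega_i$ we have $|y-x_j|\ge\frac12|x_i-x_j|$ and $|y-x_i|+|y-x_j|\ge|x_i-x_j|$. So, for $0<\eta<a<b$,
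\[
a|y-x_i|+b|y-x_j|\ge\eta|y-x_i|+\tfrac12(a+b-\eta)|x_i-x_j| .
\]
If $a+b>2$, taking $\eta$ small gives
\[
\sum_{i\ne j}\int_{\Omega_i}e^{-a|y-x_i|-b|y-x_j|}=o(1)T .
\]
Let $\sigma=\frac12\min(1,p-1)$. Because the separation is at least $1$, on $\Omega_i$ we have
\[
W^{p-1}\le Ce^{-\sigma|y-x_i|},\qquad W\le Ce^{-(1-\sigma)|y-x_i|},\qquad v_i^2\le C\sum_{j\ne i}e^{-(2-\sigma/2)|y-x_j|}.
\]
Taking $(a,b)=(\sigma,2-\sigma/2)$ and $(a,b)=(1-\sigma,p)$, we get
\begin{equation}\label{B1}
\sum_i\int_{\Omega_i}\Big(W^{p-1}v_i^2+W\sum_{j\ne i}U_j^p\Big)=o(1)T .
\end{equation}

On $\Omega_i$ we have $0\le\mathcal E\le pW^{p-1}v_i$, which gives the first claim. Also
\[
W^{p+1}=U_i^{p+1}+(p+1)U_i^pv_i+O(W^{p-1}v_i^2).
\]
By \eqref{B1}, replacing $\Omega_i$ by $\R^N$ in the integrals of the first two terms costs $o(1)T$ in total. Since $\|W\|^2=k\kappa+\sum_i\int U_i^pv_i$, we obtain
\[
I_0(W)=kc_0-\frac12\sum_{i\ne j}\int U_i^pU_j+o(1)T .
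\]
Finally, $\int U_i^pU_j$ is comparable to $U(x_i-x_j)$, by the decay of $U$ and $p>1$.
\end{proof}

The last lemma is a weighted form of the geometric separator argument of Miller, Teng, Thurston and Vavasis \cite{MTTV}. It is a discrete analogue of the width--volume inequality of Guth \cite{Gu}. Recall that $s=N/(N-1)$.

\begin{lemma}\label{sep}
Let $\mathcal A$ be a finite set of cubes with weights $w_Q\ge0$, and let $m(\mathcal A)=\sum_{\mathcal A}w_Q^s$. Then $\mathcal A$ can be ordered so that, for every initial segment, the cubes of the segment which share a face with a cube of $\mathcal A$ outside the segment have total weight at most $C_Nm(\mathcal A)^{1/s}$.
\end{lemma}

\begin{proof}
Let $\vartheta=\frac12\,5^{-N}$, and define $C_N$ by $C_N=5+C_N(1-\vartheta)^{1/s}$. We argue by induction on the number of cubes, and we may assume that $m=m(\mathcal A)>0$. Identify cubes with points of $\mathbb Z^N$, with the maximum norm, and give weight $0$ to the cubes outside $\mathcal A$. It is enough to split $\mathcal A$ into parts $\mathcal A_0,\mathcal A_1,\mathcal A_2$ such that
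\[
\sum_{\mathcal A_0}w_Q\le5m^{1/s},\qquad m(\mathcal A_1),\ m(\mathcal A_2)\le(1-\vartheta)m,
\]
and no cube of $\mathcal A_1$ shares a face with a cube of $\mathcal A_2$. Indeed, we then list $\mathcal A_0$ first, followed by $\mathcal A_1$ and $\mathcal A_2$ in the orders given by induction.

Let $n\ge0$ be the least integer such that some closed ball $B(z,n)$ satisfies $m(B(z,n))\ge\vartheta m$. If $n=0$, take $\mathcal A_0=\{z\}$ and $\mathcal A_1=\emptyset$.

If $n\ge1$, then $B(z,2n)$ is covered by $5^N$ balls of radius $n-1$, so $m(B(z,2n))\le m/2$. By H\"older's inequality its total weight is at most $(4n+1)m^{1/s}$. Hence, for some integer $t\in(n,2n]$, the cubes at distance exactly $t$ from $z$ have total weight at most $5m^{1/s}$. Let $\mathcal A_0$, $\mathcal A_1$ and $\mathcal A_2$ consist of the cubes of $\mathcal A$ whose distance from $z$ is equal to, less than, and greater than $t$.
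\end{proof}

\end{document}
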